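\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{MainTheorem}{Main Theorem}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathbb{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\g}[1]{\mathfrak{#1}}
\newcommand{\II}{I\!I}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\begin{document}
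\title[Isoparametric hypersurfaces in hyperbolic spaces]{Isoparametric hypersurfaces in symmetric spaces of noncompact type and rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify isoparametric hypersurfaces in the quaternionic hyperbolic spaces and in the Cayley hyperbolic plane. This completes their classification in the symmetric spaces of noncompact type and rank one.
\end{abstract}

\maketitle

\section{Introduction and main result}

A hypersurface is called isoparametric when it has constant mean curvature and so do its nearby, locally defined, parallel hypersurfaces. D\'iaz-Ramos, Dom\'inguez-V\'azquez and Sanmart\'in-L\'opez \cite{DDS} determined all such hypersurfaces in complex hyperbolic spaces. We extend their theorem to the hyperbolic spaces over the quaternions and the octonions.

\begin{MainTheorem}
Let $\bar M=\F H^n$, where $\F\in\{\C,\HH,\OO\}$, $n\geq2$, and $n=2$ if $\F=\OO$. A connected hypersurface of $\bar M$ is isoparametric if and only if it is congruent to an open part of:
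\begin{enumerate}[{\rm (i)}]
\item a tube around a totally geodesic $\F H^l$, $l\in\{0,\dots,n-1\}$, or
\item a tube around a totally geodesic $\R H^n\subset\C H^n$, $\C H^n\subset\HH H^n$ or $\HH H^2\subset\OO H^2$, or
\item a horosphere, or
\item the minimal hypersurface $W_{\g w}$, with $\g w$ a real hyperplane of $\g g_1\cong\F^{n-1}$, or one of its equidistant hypersurfaces, or
\item a tube around the minimal submanifold $W_{\g w}$, with $\g w$ a real subspace of $\g g_1$ of codimension at least two.
\end{enumerate}
\end{MainTheorem}

Here $\g a\oplus\g g_1\oplus\g g_2$ is the solvable part of an Iwasawa decomposition of the isometry algebra of $\bar M$, with $\g g_1$ and $\g g_2$ the positive root spaces. The submanifold $W_{\g w}$ is the orbit, through the base point $o$, of the connected subgroup with Lie algebra $\g a\oplus\g w\oplus\g g_2$. The hypersurfaces (i)--(iv) are homogeneous \cite{BB,BT}. Those in (v) were shown to be isoparametric by D\'iaz-Ramos and Dom\'inguez-V\'azquez \cite{DD}, and are inhomogeneous in general. They include (i) for $l\geq1$.

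The theorem assumes neither completeness nor anything about the principal curvatures. For $\F=\C$ it is the theorem of \cite{DDS}, which our proof does not use. Together with Cartan's classification in $\R H^n$ \cite{Ca}, it covers all symmetric spaces of noncompact type and rank one.

\begin{corollary}
Every connected isoparametric hypersurface of $\F H^n$ is an open part of a leaf of an isoparametric family that fills $\F H^n$. This family has at most one focal submanifold, which is homogeneous.
\end{corollary}

The principal curvatures of the examples were computed in \cite{DD}, and homogeneity was decided in \cite{BB,BT,DDR}. With those results we obtain:

\begin{corollary}
An isoparametric hypersurface of $\HH H^n$ has constant principal curvatures unless it is of type {\rm (v)} and $\g w^\perp$ has nonconstant quaternionic K\"ahler angle. Every isoparametric hypersurface of $\OO H^2$ has constant principal curvatures. Up to congruence, $\OO H^2$ has exactly one inhomogeneous isoparametric family, namely the one with $\dim\g w=3$.
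\end{corollary}

Let $K_0$ be the group of isometries that fix $o$ and the point at infinity of the Iwasawa decomposition. Let $\mathcal F_H$, $\mathcal F_o$ and $\mathcal F_{\mathrm{(ii)}}$ be the families of horospheres, of concentric spheres and of the tubes in (ii).

\begin{theorem}\label{th:moduli}
The congruence classes of isoparametric families of hypersurfaces of $\F H^n$ are parametrized by
\[
\{\mathcal F_H,\mathcal F_o,\mathcal F_{\mathrm{(ii)}}\}\amalg\coprod_{l=0}^{\dim\g g_1-1}G_l(\g g_1)/K_0,
\]
where $G_l(\g g_1)$ is the Grassmannian of real $l$-dimensional subspaces of $\g g_1$.
\end{theorem}

The compact side of the problem has been studied intensively. We refer to \cite{Chi} for spheres, to \cite{Do,DG,DK} for complex and quaternionic projective spaces, and to \cite{DMR} for the Cayley projective plane. In $\HH H^n$ and $\OO H^2$, as far as we know, earlier classifications needed an additional hypothesis. Homogeneous hypersurfaces were classified by Berndt and Tamaru \cite{BT} and by D\'iaz-Ramos, Dom\'inguez-V\'azquez and Rodr\'iguez-V\'azquez \cite{DDR}. Csik\'os and Horv\'ath \cite{CH} classified the isoparametric functions on Damek--Ricci spaces that are, in half-space coordinates, a polynomial divided by the height. We use the symmetry of $\bar M$ throughout, and do not treat the nonsymmetric Damek--Ricci spaces.

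The proof in \cite{DDS} lifts the hypersurface to anti-De Sitter space and goes through the four Jordan forms of a Lorentzian shape operator. Over $\HH$ the lift has index three, and over $\OO$ there is no lift. We keep two ideas from \cite{DDS}: one starts from a formula of Cartan type, and one finds the point at infinity of $W_{\g w}$ as a distinguished null direction. Our Cartan formula concerns complex focal radii, a notion due to Koike, who proved such a formula for curvature-adapted hypersurfaces \cite{Ko}; see also Hahn \cite{Ha} for semi-Riemannian space forms. We derive it from Laplace's method, with no assumption on the shape operator. We then replace the lift by the dual submanifold, in the sense of projective duality, inside the semi-Riemannian symmetric space of hyperplanes of $\bar M$. The main step (Proposition~\ref{th:nondeg}) studies the null geodesics of this dual submanifold. In the language of the lift, it excludes Jordan blocks of size greater than three for the real eigenvalue.

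Section~\ref{sec:prelim} fixes notation and introduces the space of hyperplanes. Section~\ref{sec:cartan} proves Cartan's formula, and Section~\ref{sec:dual} studies the dual submanifold. The focal submanifold is identified in Section~\ref{sec:rigidity}, and the proofs are completed in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Hyperbolic spaces}\hfill

The facts in this subsection are standard. We normalize the sectional curvature of $\bar M$ to lie in $[-4,-1]$ and put
\[
q=\dim_\R\F-1,\qquad p=(n-1)(q+1),\qquad h=p+2q.
\]
Let $\g g$ be the Lie algebra of the isometry group. Each $x\in\bar M$ gives a Cartan involution $\theta_x$ and a decomposition $\g g=\g k\oplus\g p$. We identify $T_x\bar M$ with $\g p$, so that the metric $\langle\cdot,\cdot\rangle$ is the restriction of a multiple $\mathcal B$ of the Killing form. The Killing field of $K\in\g g$ has value $K_{\g p}$ at $x$, and $\bar\nabla_XK=[K_{\g k},X]$.

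For a unit vector $\xi\in\g p$, the map $\ad\xi$ has eigenspaces $\g g_a(\xi)$, $a=0,\pm1,\pm2$. We have $\xi^\perp=\g v\oplus\g z$, where $(\ad\xi)^2$ equals $1$ on $\g v=\g v_\xi$ and $4$ on $\g z=\g z_\xi$. These spaces have dimensions $p$ and $q$. Put $\F\xi=\R\xi\oplus\g z$. Then $\F\eta=\F\xi$ for unit $\eta\in\F\xi$, and $|\pr_{\F\xi}\eta|=|\pr_{\F\eta}\xi|$ for all unit vectors $\xi,\eta$.

The spaces $\F\xi$ and $\g v$ are tangent to totally geodesic submanifolds $\F H^1$ and $\F H^{n-1}$, which we call \emph{lines} and \emph{hyperplanes}. Lines have constant curvature $-4$. The reflections in this line and in this hyperplane act on $\g g$ as $e^{\ii\pi\ad\xi}$ and $\theta_xe^{\ii\pi\ad\xi}$. By the law of cosines, for a unit speed geodesic $\gamma$,
\begin{equation}\label{eq:cos}
\cosh\bigl(2\dist(y,\gamma(s))\bigr)=c_0(y)+c_+(y)e^{2s}+c_-(y)e^{-2s},
\end{equation}
with smooth coefficients.

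\subsection{Jacobi fields}\hfill

We describe a tangent vector to the unit tangent bundle at $(x,\xi)$ by the initial values $(J,J')$ of a Jacobi field. The unit normal bundle $\nu^1\Sigma$ of a submanifold $\Sigma$ is a Legendre submanifold. Conversely, a Legendre submanifold whose projection has constant rank is locally the unit normal bundle of its image. The tangent spaces of a Legendre submanifold are Lagrangian subspaces $L\subset\xi^\perp\oplus\xi^\perp$.

Any Lagrangian subspace can be written as
\[
L=\{(X,\Ss X+\eta): X\in\mathcal T,\ \eta\in\nu\cap\xi^\perp\},
\]
where $\mathcal T\subset\xi^\perp$ is a subspace, $\nu$ is its orthogonal complement in $T_x\bar M$, and $\Ss$ is a symmetric operator on $\mathcal T$. We define symmetric operators on $\mathcal T$ by
\[
\langle\Pi X,X\rangle=|X_{\g z}|^2,\qquad P(z)=z^2+z\Ss+\Pi .
\]
For $L=T_\xi(\nu^1\Sigma)$ we have $\mathcal T=T_x\Sigma$ and $\Ss X=(\bar\nabla_X\xi)^\top$, and we write $\Ss_\xi$, $\Pi_\xi$, $P_\xi$. We extend these to all normal vectors, $\Ss_\xi$ being linear and $\Pi_\xi$ quadratic in $\xi$.

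With $z=\coth s$, the Jacobi field with initial values $(J,J')$ is, in a parallel frame,
\begin{equation}\label{eq:jacobi}
J(s)=\sinh s\,(J'_{\g v}+zJ_{\g v})+\sinh^2s\,\bigl((1+z^2)J_{\g z}+zJ'_{\g z}\bigr).
\end{equation}
Let $D_L(s)$ be the determinant of the map $L\to\xi^\perp$, $(J,J')\mapsto J(s)$. It is defined up to a constant factor. The map $(J,J')\mapsto J'+zJ+z^{-1}J_{\g z}$ is block triangular on $L$, so
\begin{equation}\label{eq:DP}
D_L(s)=c\,\sinh^h(s)\,z^{\,q-\dim\mathcal T}\det P(z),\qquad c\neq0 .
\end{equation}

\subsection{The submanifolds $W_{\g w}$}\label{sec:W}\hfill

Fix a unit vector $B\in T_o\bar M$, and put $\g a=\R B$ and $\g g_a=\g g_a(B)$. Then $\bar M$ is isometric to the group $AN$ with Lie algebra $\g a\oplus\g g_1\oplus\g g_2$ and a left-invariant metric. The fibers of the projection $AN\to N/[N,N]\cong\g g_1$ are the lines through the endpoint of the geodesic with initial vector $B$. They are tangent to the left-invariant distribution $\g a\oplus\g g_2$.

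Let $\Sigma$ be the preimage of a submanifold $\Sigma_0\subset\g g_1$. In the left-invariant frame its tangent space is $\g a\oplus\g w\oplus\g g_2$, where $\g w$ is the tangent space of $\Sigma_0$. The formula for the Levi-Civita connection of $AN$ (see \cite[\S2.2 and \S4.1]{DD}) gives
\begin{equation}\label{eq:W}
\Ss_\xi=\Nn+\Nn^t+\Ss^0,\qquad \Nn^t\Nn=\Pi_\xi .
\end{equation}
Here $\Nn$ and $\Ss^0$ vanish on $\g a\oplus\g g_2$, the map $\Nn$ sends $X\in\g w$ to a fixed multiple of $[\xi,X]\in\g g_2$, and $\Ss^0\colon\g w\to\g w$ is a nonzero multiple of the Euclidean shape operator of $\Sigma_0$.

If $\Sigma_0=\g w$, then $\Sigma=W_{\g w}$ and $P_\xi(z)=(z+\Nn)^t(z+\Nn)$ with $\Nn^2=0$. By \eqref{eq:DP}, $D_L$ is independent of $\xi$. This recovers the fact that the tubes around $W_{\g w}$ are isoparametric.

\subsection{The space of hyperplanes}\hfill

Let $M^*$ be the set of hyperplanes of $\bar M$, each identified with its reflection $\tau$. It is a symmetric space. Its tangent space at $\tau$ is the $(-1)$-eigenspace $\g q\subset\g g$ of $\tau$, and we give it the metric $g=-\mathcal B$. Its connection is denoted by $\nabla$, and its curvature by $R(u,v,w,w')=-g([[u,v],w],w')$.

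If the hyperplane passes through $x$ with unit normal $\xi$, then
\[
\g q=\F\xi\oplus\hat{\g v},\qquad \hat X=[X,\xi]\quad(X\in\g v).
\]
The sum is orthogonal, $g=-\langle\cdot,\cdot\rangle$ on $\F\xi$, and $g(\hat X,\hat X)=|X|^2$. Let $Z$ denote $\xi$ regarded as an element of $\g q$.

The map $(x,\xi)\mapsto(\tau,Z)$ is an equivariant diffeomorphism from the unit tangent bundle of $\bar M$ onto the bundle of unit timelike vectors of $M^*$. It is injective because $\theta_x=\tau e^{\ii\pi\ad Z}$. It is surjective because each unit timelike vector of $\g q$ has the form $\cosh t\,\xi'+\sinh t\,[B,\xi']=\Ad(e^{tB})\xi'$, with unit vectors $\xi'\in\F\xi$ and $B\in\g v$.

Move $(x,\xi)$ by a Killing field $K$. Then $(J,J')=(K_{\g p},[K_{\g k},\xi])$, while $\tau$ moves with velocity $v=K_{\g q}$, and $\nabla_vZ=[K-K_{\g q},Z]$. Hence the two contact structures agree, and for $J\perp\xi$,
\begin{equation}\label{eq:dual}
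v=J_{\g z}+\widehat{J'_{\g v}},\qquad \nabla_vZ=J'_{\g z}+\widehat{J_{\g v}} .
\end{equation}

For $Z\in\g q$ define a symmetric bilinear form $H_Z$ on $\g q$ by
\begin{equation}\label{eq:H}
R(v,Z,Z,v)=g(Z,Z)g(v,v)-4g(Z,v)^2+3H_Z(v,v).
\end{equation}
It is quadratic in $Z$, and $H_Z(v,v)=H_v(Z,Z)$. If $Z$ is a unit timelike vector, then $H_Z(v,v)=|\pr_{\F Z}v|^2$, where $\F Z=\F\xi$. In particular $\ker H_Z=\hat{\g v}$.

\begin{lemma}\label{th:null}
Let $A\in\g q$ be a nonzero null vector. Write $A=U+[B,U]$ with $U\in\F\xi$ and $B\in\g v$. Then $|B|=1$, and:
\begin{enumerate}[{\rm (i)}]
\item $\g q=\g q_1\oplus\g q_0\oplus\g q_{-1}$, where $\g q_a=\g q\cap\g g_a(B)$, and $\g q_{\pm1}=\{U'\pm[B,U']:U'\in\F\xi\}$.
\item $H_A$ is positive semidefinite with kernel $\g q_1\oplus\g q_0=\g q_1^\perp$. On this kernel $g$ is positive semidefinite with radical $\g q_1$.
\item $K\mapsto[K,Z]$ maps $\g g_2(B)$ isomorphically onto $\g q_1\cap Z^\perp$, and $\Ad(e^{sK})Z=Z+s[K,Z]$. The curve $e^{sK}x$ has initial velocity $Y=K_{\g p}\in\g z_B$ and initial acceleration $2|Y|^2B$.
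\item $\g q_1\oplus\g q_{-1}=\F\xi\oplus\widehat{\F B}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $g(A,A)=(|B|^2-1)|U|^2$, so $|B|=1$. Since $\F B\subset\g v$, the involution $\tau$ fixes $B$ and $\g g_{\pm2}(B)$. Since $\F\xi\subset\g v_B$, (i) follows. The space $\g q_0$ is orthogonal to $\F\xi$, hence spacelike. Invariance of $H$ under $\Ad(e^{tB})$ shows that $\g q_1\oplus\g q_0\subset\ker H_A$. Also $H_A(v,v)=H_v(A,A)>0$ for nonzero $v\in\F\xi$. This gives (ii).

An element of $\g g_2(B)$ has the form $K=Y+\frac12[B,Y]$ with $Y\in\g z_B$. The vector $[K,Z]$ lies in $\g q_1\cap Z^\perp$, commutes with $K$, and has $\hat{\g v}$-component $\hat Y$. The acceleration is $[K_{\g k},Y]=2|Y|^2B$. A dimension count gives (iii), and (iv) follows because $Z+\hat B\in\g q_1$.
\end{proof}

We write $\F A=\g q_1$, which depends only on $A$. We denote by $[A]$ the endpoint of the geodesic with initial vector $B$. It is the only point at infinity whose nilpotent Iwasawa algebra contains $A$, so it does not depend on $x$. For nonzero $A'\in\F A$ we have $\F A'=\F A$ and $[A']=[A]$.

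\section{Cartan's formula}\label{sec:cartan}

Let $M$ be a connected isoparametric hypersurface, with a unit normal field $\xi$. The mean curvature of the parallel hypersurface at distance $s$ is the logarithmic derivative of $D_L$, where $L=T_\xi(\nu^1M)$. Hence $D=D_L$, normalized by $D(0)=1$, is the same at all points. As $e^{hs}D(s)$ is a polynomial in $e^{2s}$,
\[
D(s)=c\,e^{\kappa s}\prod_a\sinh^{m_a}(s-s_a),
\]
where $\kappa$ is real and the complex numbers $s_a$ are distinct modulo $\pi\ii$.

\begin{proposition}\label{th:cartan}
Either $D(s)=e^{\pm hs}$, or else $\kappa=0$, $\sum m_a=h$, all $s_a$ have the same real part, and
\begin{equation}\label{eq:cartan}
\sum_{b\neq a}m_b\coth(s_a-s_b)=0\quad\text{for each }a .
\end{equation}
\end{proposition}

\begin{proof}
Let $\omega(s)=\sinh^p(s)\,(\frac12\sinh2s)^q$ be the volume density of geodesic spheres. Put $V=(\sqrt D)''/\sqrt D$ and $V_0=(\sqrt\omega)''/\sqrt\omega$. We first show that $V-V_0$ has a primitive that is a rational function of $e^{2s}$.

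Fix $x_0\in M$, with normal geodesic $\gamma$. Let $\chi$ be a function on $M$ with small compact support that equals $1$ near $x_0$. Let $y$ be close to a point of $\gamma$ with small positive parameter, and let $s=s(y)$ be its distance from $M$. On the support of $\chi$, the function $\delta=\dist(\cdot,y)$ has a unique minimum, with value $s$ and Hessian determinant $D(s)/\omega(s)$. Laplace's method (see \cite[\S7.7]{Ho}) gives, as $\lambda\to\infty$,
\[
f_\lambda(y):=\int_M\chi\,\frac{e^{-\lambda\delta}}{\sqrt{\omega(\delta)}}
=\Bigl(\frac{2\pi}{\lambda}\Bigr)^{\frac{p+q}2}\frac{e^{-\lambda s}}{\sqrt{D(s)}}\Bigl(1+\frac{\beta(y)}{\lambda}+O(\lambda^{-2})\Bigr).
\]
The function $\beta$ is smooth, and the expansion may be differentiated in $y$. In the variable $y$ we have $\Delta\delta=(\omega'/\omega)(\delta)$, so
\[
(\Delta-\lambda^2)f_\lambda=-\int_M\chi\,V_0(\delta)\,\frac{e^{-\lambda\delta}}{\sqrt{\omega(\delta)}} .
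\]
We apply $\Delta-\lambda^2$ to the expansion, use $\Delta s=D'/D$, and compare leading terms. The result is $2\partial_s\beta=V_0-V$.

In coordinates on $M$, the number $\beta(\gamma(s))$ is a polynomial in the inverse Hessian of $\delta$ at $x_0$, the derivatives of $\delta$ of positive order, and the logarithmic derivatives of the amplitude. By \eqref{eq:cos}, all of these are rational functions of $e^{2s}$. So $\beta(\gamma(s))$ is rational in $e^{2s}$, as claimed.

Thus $(V-V_0)\,ds$ has no residues on the Riemann sphere with coordinate $e^{2s}$. Note that $V=\frac12(D'/D)'+\frac14(D'/D)^2$. The function $V_0$ is even about each of its poles, and tends to $h^2/4$ as $s\to\pm\infty$. The residues at $e^{2s}=0,\infty$ give $(\kappa\pm\sum m_a)^2=h^2$. Hence either $D=e^{\pm hs}$, or $\kappa=0$ and $\sum m_a=h$. In the second case the residue at $s_a$ gives \eqref{eq:cartan}. Finally, $\operatorname{Re}\coth\zeta$ has the sign of $\operatorname{Re}\zeta$. Applying \eqref{eq:cartan} to a zero with maximal real part shows that all real parts agree.
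\end{proof}

\begin{proposition}\label{th:core}
Either $M$ is an open part of a horosphere, or an open subset of $M$ is contained in a tube, or a parallel hypersurface, of a submanifold $\Sigma$ with the following property. Let $d$ and $k$ be the dimension and codimension of $\Sigma$. There are $r\geq0$ and constants $\mu_1,\dots,\mu_r>0$ such that, for all unit normal vectors $\xi$,
\begin{equation}\label{eq:det}
\det P_\xi(z)=z^{2(d-r)}\prod_{a=1}^r(z^2+\mu_a^2).
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $D=e^{hs}$, after reversing $\xi$ if necessary. By \eqref{eq:DP}, the operator $z^{-1}P(z)$ of $M$ is invertible for $|z|>1$. It is negative definite for $z\ll0$, so $\Ss\leq1+\Pi$. Since $\tr\Ss=h=\tr(1+\Pi)$, equality holds. The $M$-Jacobi fields then decay exponentially as $s\to-\infty$. So the normal geodesics are asymptotic, and $M$ lies in a horosphere.

Otherwise let $s_0$ be the common real part of the $s_a$. The order of a real zero of $D$ equals the nullity of the normal exponential map. Hence $x\mapsto\exp(s_0\xi_x)$ has constant rank, and locally its image is a submanifold $\Sigma$. The normal geodesics of $M$ give an open subset of $\nu^1\Sigma$. On it, $D_L$ has $h$ zeros modulo $\pi\ii$, all purely imaginary. By \eqref{eq:DP}, the real monic polynomial $\det P_\xi$ is independent of $\xi$ and has purely imaginary roots. This is \eqref{eq:det}. After shrinking $\Sigma$, it holds for all unit normals by analyticity in $\xi$.
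\end{proof}

From now until the end of Section~\ref{sec:rigidity}, $\Sigma$ is as in Proposition~\ref{th:core}. A Lagrangian subspace $L$ will be called \emph{admissible} if $D_L$ is a multiple of
\[
\sinh^{k-1}(s)\,\cosh^{d+q-2r}(s)\prod_{a=1}^r(\cosh^2s+\mu_a^2\sinh^2s).
\]
Equivalently, $\dim\mathcal T=d$ and $P$ satisfies \eqref{eq:det}. A limit of admissible subspaces is admissible. Let $m$ be the number of indices $a$ with $\mu_a=1$.

\begin{lemma}\label{th:P}
For an admissible subspace the following hold.
\begin{enumerate}[{\rm (i)}]
\item $P(z)$ is positive definite for real $z\neq0$. If $\Pi X=0$, then $\langle\Ss X,X\rangle=0$.
\item $\tr\Ss^2=2\tr\Pi-2\sum\mu_a^2$.
\item $\mu_a\leq1$ for all $a$, and $\mathcal E=\ker(\Pi-1)\cap\ker\Ss$ has dimension $m$.
\item If $r\geq1$, then $2(d-r)\leq p$. If $m\geq1$, then $k-d\geq q+1-2m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $P(z)$ is positive definite for large $|z|$ and invertible for real $z\neq0$. Letting $z\to0$ from both sides gives the rest of (i). Comparing the top coefficients in \eqref{eq:det} gives (ii).

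If $P(\ii\mu)X=0$ for a complex vector $X$, then $\langle\Pi X,\bar X\rangle=\mu^2|X|^2$. As $\Pi\leq1$, we get $\mu\leq1$, and $\mu=1$ forces $\Pi X=X$ and $\Ss X=0$. So $P(z)=z^2+1$ on $\mathcal E$, and $P(\ii)$ is invertible on $\mathcal E^\perp$. This proves (iii).

Let $\mu$ be the largest $\mu_a$. At the zero with $\coth s=\ii\mu$, formula \eqref{eq:cartan} reads
\[
(k-1)\mu=\frac{d+q-2r}{\mu}+\sum_{\mu'}\frac{1+\mu\mu'}{\mu-\mu'},
\]
where $\mu'$ runs through those of $\pm\mu_1,\dots,\pm\mu_r$ that differ from $\mu$. All terms are nonnegative, so $k-1\geq d+q-2r$. Since $k+d=p+q+1$, this says $2(d-r)\leq p$. If $\mu=1$, each pair $\pm\mu_a$ with $\mu_a<1$ contributes at least $2$ to the sum. Thus $k-1\geq d+q-2m$.
\end{proof}

\section{The dual submanifold}\label{sec:dual}

Choose a connected open subset $\Ll\subset\nu^1\Sigma$ on which the map $(x,\xi)\mapsto\tau\in M^*$ has constant rank. After shrinking $\Ll$, its image is a submanifold $\Sigma^*$ of $M^*$. The metric of $\Sigma^*$ may be degenerate. We put
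\[
T=T_\tau\Sigma^*,\qquad \Lambda=T^\perp,\qquad T_0=T\cap\Lambda,\qquad j=\dim T_0,
\]
and we may assume that $j$ is constant. For $Z\in\Lambda$ let $\II_Z(v,w)=g(\nabla_vw,Z)$. This is a symmetric form on $T$, linear in $Z$.

Being Legendre, $\Ll$ is an open subset of the bundle $\Ll^*$ of unit timelike vectors in $\Lambda$. \emph{All tangent spaces of $\Ll^*$ are admissible.} Indeed, admissibility is an analytic condition on $Z$ and is invariant under $Z\mapsto-Z$, while each fiber of $\Ll^*$ is connected up to sign. In particular, $\Ll^*\to\bar M$ has constant rank $d$. So near any of its points, $\Ll^*$ is the unit normal bundle of a submanifold that satisfies \eqref{eq:det}. We denote these submanifolds by $\Sigma$ as well.

\subsection{Algebraic study of the dual submanifold}\hfill

Let $L$ be an admissible subspace at $(\tau,Z)$. Through \eqref{eq:dual}, it determines the space $T$ of all vectors $v$, its radical $T_0$, and the form $\II_Z(v,w)=-g(\nabla_vZ,w)$ on $T$. For tangent spaces of $\Ll^*$ these are the objects above. Put $j=\dim T_0$ and $\rho=\rank\Pi$.

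Fix a complement $T_1$ of $T_0$ in $T$. For $A\in T_0$ define $y_A=y(Z,A)\in T_1$ by $g(y_A,v)=-\II_Z(A,v)$ for all $v\in T_1$. For $A,C\in T_0$ put
\[
\Theta_Z(A,C)=H_Z(A,C)+g(y_A,y_C),\qquad
\Psi_Z(A)=\II_Z(y_A,y_A)-2H_Z(A,y_A).
\]

\begin{proposition}\label{th:Q}
For an admissible subspace the following hold.
\begin{enumerate}[{\rm (i)}]
\item $H_Z|_T$ has rank $\rho$, and $\II_Z$ vanishes on its kernel $T\cap\hat{\g v}$. For $X\in\g v$ and $U\in\g z$, we have $X+U\in\nu$ if and only if $\hat X\in T$ and $\II_Z(\hat X,\cdot)=H_Z(U,\cdot)$ on $T$. Every element of $T\cap\hat{\g v}$ arises in this way.
\item $\II_Z$ vanishes on $T_0\times T_0$, the form $\Theta_Z$ is positive semidefinite, and $\Psi_Z$ vanishes on $\ker\Theta_Z$.
\item The index of $g|_T$ is $\rho-j$. It is at least $r$, with equality if and only if $\Theta_Z$ is positive definite.
\end{enumerate}
\end{proposition}

\begin{proof}
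By \eqref{eq:dual}, $H_Z(v,v)=|J_{\g z}|^2$ and $\II_Z(v,v)=\langle J_{\g z},J'_{\g z}\rangle-\langle J_{\g v},J'_{\g v}\rangle$. With Lemma~\ref{th:P}(i), this gives the first sentence of (i). Since $L$ is Lagrangian, the condition on $X$ and $U$ says exactly that $(0,X+U)\in L$. A suitable $U$ exists for each $\hat X\in T$, because $\II_Z(\hat X,\cdot)$ vanishes on the kernel of $H_Z|_T$.

Now consider the forms $Q(z)=-g+z\II_Z+z^2H_Z$ on $T$, and the map
\[
E_z\colon L\to Z^\perp\subset\g q,\qquad E_z(J,J')=(1+z^2)J_{\g z}+zJ'_{\g z}+\widehat{J'_{\g v}}+z\widehat{J_{\g v}} .
\]
Direct substitution gives, for $v$ as in \eqref{eq:dual} and $w\in T$,
\begin{equation}\label{eq:QP}
Q(z)(v,w)=-g(E_z(J,J'),w),\qquad
Q(z)(v,v)=\langle P(z)J,J\rangle-|J'_{\g v}+zJ_{\g v}|^2 .
\end{equation}
Let $L_0\subset L$ be the subspace where $v=0$. On $L_0$, the map $E_z$ is $z$ times an isomorphism onto $T^\perp\cap Z^\perp$. So $\det E_z$ is a multiple of $z^{\dim L_0}\det Q(z)$. By \eqref{eq:jacobi}, it is also a multiple of $z^{d+q-2r}\prod(z^2+\mu_a^2)$.

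On $T\cap\hat{\g v}$ we have $Q(z)=-g$, which is negative definite. It follows that $\det Q(z)$ has degree $2\rho$, and that $Q(z)$ has exactly $\rho$ positive eigenvalues for large $|z|$. Therefore
\begin{equation}\label{eq:detQ}
\det Q(z)=c\,z^{2(\rho-r)}\prod(z^2+\mu_a^2),\qquad c\neq0,
\end{equation}
and $Q(z)$ has exactly $\rho$ positive eigenvalues for all real $z\neq0$.

For small $z$ and $A\in T_0$, let $v_A(z)\in A+T_1$ be $Q(z)$-orthogonal to $T_1$. Then $v_A(z)=A-zy_A+O(z^2)$. The Schur complement $\Xi(z)(A,C)=Q(z)(v_A(z),v_C(z))$ satisfies
\begin{equation}\label{eq:Xi}
\Xi(z)(A,A)=z\II_Z(A,A)+z^2\Theta_Z(A,A)+z^3\Psi_Z(A)+O(z^4).
\end{equation}
We claim that $\Xi(z)$ is positive definite for small real $z\neq0$. It is nondegenerate by \eqref{eq:detQ}. Suppose that it has an eigenvalue $-\varepsilon<0$ with unit eigenvector $A$, for a fixed auxiliary norm. The functional $Q(z)(v_A(z),\cdot)$ then has norm $O(\varepsilon)$. Choose $(J,J')\in L$ over $v_A(z)$. By adding an element of $L_0$, we can make $E_z(J,J')$ of size $O(\varepsilon)$, uniformly in $z$. The second identity in \eqref{eq:QP} and Lemma~\ref{th:P}(i) give $-\varepsilon\geq-c'\varepsilon^2$ for a constant $c'$. This is impossible, because $\varepsilon=O(z)$.

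The claim and \eqref{eq:Xi}, for both signs of $z$, give (ii). Counting the positive eigenvalues of $Q(z)$ for small $z$ shows that $\rho$ is the index of $g|_T$ plus $j$. Finally, $\det\Xi(z)$ vanishes to order $2(\rho-r)$ at $z=0$. By \eqref{eq:Xi} this order is at least $2j$, with equality exactly when $\Theta_Z$ is nondegenerate.
\end{proof}

We return to $\Sigma^*$ and choose $T_1$ smoothly. The quantities $y(Z,A)$, $\Theta_Z$ and $\Psi_Z$ are polynomial in $Z\in\Lambda$. The next lemma is the only information about other normal directions of $\Sigma$ that we need when $r=0$.

\begin{lemma}\label{th:horocycle}
Let $(\tau,Z)\in\Ll^*$ correspond to $(x,\xi)$. Let $0\neq A\in T_0$, and let $B\in T_x\bar M$ be the unit vector pointing to $[A]$. Then no $\eta\in\nu_x\Sigma$ satisfies $\pr_{\F B}\eta=B$.
\end{lemma}

\begin{proof}
The curve $Z+sA$ lies in $\Ll^*$. By Lemma~\ref{th:null}(iii), its projection is a curve in $\Sigma$ with velocity $Y\in\g z_B$ and acceleration $2|Y|^2B$. Scale $A$ so that $|Y|=1$. If $\pr_{\F B}\eta=B$, then $\langle\Ss_\eta Y,Y\rangle=-2$ and $\langle\Pi_\eta Y,Y\rangle=|\pr_{\F Y}\eta|^2=1$. So $\langle P_\eta(1)Y,Y\rangle=0$, contrary to Lemma~\ref{th:P}(i).
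\end{proof}

\subsection{Covariant derivatives}\hfill

Let $A$ and $C$ be sections of $T_0$. By Proposition~\ref{th:Q}(ii), $\II_Z(A,C)=0$ for all $Z\in\Lambda$, so $\nabla_AC\in T$. For tangent $v$,
\[
g(\nabla_AC,v)=-\II_C(A,v)=-g(C,\nabla_vA)=g(\nabla_vC,A)=\II_A(C,v).
\]
Hence
\begin{equation}\label{eq:skew}
\nabla_AC\equiv y(C,A)=-y(A,C)\equiv-\nabla_CA\pmod{T_0}.
\end{equation}
In particular $\nabla_AA\in T_0$. So the geodesics of $M^*$ with initial vector in $T_0$ stay, for small time, in $\Sigma^*$ and tangent to $T_0$.

When we differentiate in a direction $A\in T_0$, we extend $Z\in\Lambda$ to a normal field with $\nabla_AZ=y_A$ at the given point. This is possible because $\nabla_AZ-y_A\in\Lambda$ for every extension. Differentiate $g(y_C,v)=-g(Z,\nabla_vC)$ along $A$ and commute $\nabla_A$ with $\nabla_v$. The result is the Codazzi equation
\begin{equation}\label{eq:codazzi}
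g(\nabla_Ay_C,v)=\II_C(y_A,v)+\II_A(y_C,v)-\II_Z(\nabla_AC,v)-R(A,v,C,Z).
\end{equation}
For $v=C$, by \eqref{eq:skew} and \eqref{eq:H}, it reduces to
\[
H_C(A,Z)+g\bigl(y(A,C),y(Z,C)\bigr)=0 .
\]
Thus $A$ lies in the kernel of the quadratic form $Z\mapsto\Theta_Z(C,C)$, that is,
\begin{equation}\label{eq:shift}
\Theta_{Z+A}=\Theta_Z\qquad(Z\in\Lambda,\ A\in T_0).
\end{equation}

\begin{lemma}\label{th:persist}
Let $(\tau,Z)\in\Ll^*$ and $A\in\ker\Theta_Z$. Extend $A$ to a section of $T_0$ with $\nabla_AA=0$ at $\tau$. Then the derivative of $\Theta_Z(A,C)$ in the direction $A$ vanishes, for every section $C$ of $T_0$.
\end{lemma}

\begin{proof}
Write $H(Z,X;v,w)$ for the polarization of $H_Z(v,w)$ in $Z$. It is a parallel tensor. If $Z$ is orthogonal to $X$, $v$ and $w$, then \eqref{eq:H} gives
\begin{equation}\label{eq:pol}
6H(Z,X;v,w)=R(v,Z,X,w)+R(v,X,Z,w).
\end{equation}
Put $y=y_A$, $y'=y_C$, $b=\nabla_CA$, and
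\[
u_1=\II_A(y,y'),\qquad u_2=\II_C(y,y),\qquad u_3=\II_Z(y,b)-H_Z(A,b).
\]
Since $A\in\ker\Theta_Z$, the number $u_3$ depends only on $b$ modulo $T_0$.

The nonnegative function $\Theta_Z(A,A)$ vanishes at our point, so its derivative along $C$ is zero. By \eqref{eq:codazzi}, half of this derivative is
\begin{equation}\label{eq:one}
0=u_1+u_2-u_3+H(Z,y';A,A)-R(C,y,A,Z).
\end{equation}
By \eqref{eq:shift}, $A\in\ker\Theta_{Z+sC}$, so $\Psi_{Z+sC}(A)=0$ for all $s$. By \eqref{eq:skew}, $y(Z+sC,A)\equiv y-sb$ modulo $T_0$. Differentiating at $s=0$ gives
\begin{equation}\label{eq:two}
0=u_2-2u_3-4H(Z,C;A,y).
\end{equation}
Using \eqref{eq:codazzi} twice, the derivative in the statement is
\[
3u_1+u_2+u_3+2H(Z,y;A,C)-R(A,y',A,Z)-R(A,y,C,Z).
\]
We subtract three times \eqref{eq:one} and add twice \eqref{eq:two}. The $u_a$ cancel. So do the terms with $y'$, because $3H(Z,y';A,A)=-R(A,y',A,Z)$. What is left is
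\[
2H(Z,y;A,C)-R(A,y,C,Z)+3R(C,y,A,Z)-8H(Z,C;A,y).
\]
Put $R_1=R(A,Z,y,C)$ and $R_2=R(A,y,C,Z)$. By \eqref{eq:pol} and the Bianchi identity, this expression equals
\[
\tfrac13(R_1-R_2)-R_2-3R_1+\tfrac43(2R_1+R_2)=0 .\qedhere
\]
\end{proof}

\subsection{Null geodesics}\hfill

Let $A$ be a nowhere zero local section of $T_0$ with $\nabla_AA=0$, and let $c$ be one of its integral curves. The vector fields $I$ along $c$ that are tangent to $\Sigma^*$ and invariant under the flow of $A$ are Jacobi fields. They span $T$ at each point of $c$.

By Lemma~\ref{th:null}(ii), $H_A(v,w)=\phi v\cdot\phi w$ for a parallel map $\phi$ from $TM^*|_c$ to Euclidean $\R^{q+1}$. Its adjoint $\phi^*$ has image $\F A$, so $\phi\phi^*=0$. By \eqref{eq:H}, our Jacobi fields satisfy
\begin{equation}\label{eq:nulljacobi}
I'=\nabla_IA,\qquad I''=-3\phi^*\phi I .
\end{equation}

\begin{proposition}\label{th:nondeg}
The form $\Theta_Z$ is positive definite at every point of $\Ll^*$. Consequently $\rho=r+j$, and $g|_T$ has index $r$.
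\end{proposition}

\begin{proof}
The index of $g|_T$ is constant on $\Sigma^*$. So by Proposition~\ref{th:Q}(iii), if the statement fails then $\Theta_Z$ is degenerate everywhere. On an open subset of $\Ll^*$ it has constant rank, and its kernels form a vector bundle.

Consider the differential equation $\dot\tau=A$, $\nabla_AZ=y(Z,A)$, $\nabla_AA=0$ for triples $(\tau,Z,A)$ with $(\tau,Z)\in\Ll^*$ and $A\in T_0$. By Lemma~\ref{th:persist}, it is tangent to the kernel bundle. We obtain a null geodesic $c(s)$ with velocity $A\neq0$, and a unit timelike normal field $Z$ along it, such that $Z'=y:=y(Z,A)$ and $\Theta_Z(A,A)=0$ for all small $s$. Extend $A$ to a section of $T_0$ with $\nabla_AA=0$.

The quadratic form $X\mapsto\Theta_X(A,A)$ on $\Lambda$ is nonnegative on the open timelike cone and vanishes at $Z$. So $Z$ lies in its kernel. This means $H_A(Z,X)=\II_X(A,y)$ for all $X\in\Lambda$, that is,
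\begin{equation}\label{eq:key}
\nabla_yA-\phi^*\phi Z\in T .
\end{equation}

We now linearize \eqref{eq:nulljacobi}, imitating the Hopf lift of \cite{DDS} along $c$. Give the bundle $TM^*|_c\oplus\R^{q+1}$ the sum metric, also denoted by $g$, and the metric connection
\[
\Dd(v,\eta)=(v'-\phi^*\eta,\ \eta'+\phi v).
\]
Put $\tilde T=T\oplus\R^{q+1}$, whose radical is $T_0$. For $(v,\eta)\in\tilde T$ define
\[
\Gamma(v,\eta)=(\nabla_vA-\phi^*\eta,\ -\phi v),\qquad \Kk=\{u\in\tilde T:\Gamma u\in\tilde T\}.
\]
The form $g(\Gamma\cdot,\cdot)$ is symmetric on $\tilde T$, and $T_0\subset\Kk$. Consider the sections $\tilde I=(I,\eta)$, with $I$ one of our Jacobi fields (possibly zero) and $\eta'=-2\phi I$. They provide a frame of $\tilde T$. By \eqref{eq:nulljacobi}, they satisfy $\Dd\tilde I=\Gamma\tilde I$ and $\Dd^2\tilde I=0$.

Let $Z_l=\Dd^l(Z,0)$ for $l\geq0$. Differentiating $g(Z_0,\tilde I)=0$ repeatedly gives
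\begin{equation}\label{eq:leibniz}
g(Z_{l+1},\tilde I)+(l+1)\,g(Z_l,\Gamma\tilde I)=0 .
\end{equation}
We claim that $Z_l\in\Kk$ along $c$ for all $l\geq1$. For $Z_1=(y,\phi Z)$ this is \eqref{eq:key}. Assume it for $Z_l$. Write $Z_l=\sum f_a\tilde I_a$ in our frame, and put $u=\sum f_a'\tilde I_a$ and $w=\Gamma Z_l$. Both are sections of $\tilde T$, and $Z_{l+1}=u+w$. Moreover $\Dd w=\Gamma u$, while $\Dd w\equiv\Gamma w$ modulo $\tilde T$. Hence
\[
Z_{l+1}-2w=u-w\in\Kk .
\]
By \eqref{eq:leibniz} and the symmetry of $\Gamma$, the element $Z_{l+1}+(l+1)w$ of $\tilde T$ lies in the radical, hence in $\Kk$. These two facts give $Z_{l+1}\in\Kk$, proving the claim.

In particular $g(Z_0,Z_l)=0$ along $c$ for $l\geq1$. By differentiation, $g(Z_a,Z_l)=0$ whenever $a+l\geq1$. Also $g(Z_0,Z_0)=-1$. Write $Z_l=(v_l,\eta_l)$ at one point. Taking $\tilde I=(0,\eta)$ in \eqref{eq:leibniz} gives $\eta_{l+1}=(l+1)\phi v_l$.

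Let $l$ be minimal such that there is a relation $\sum_{a=0}^lc_a\phi v_a=0$ with $c_l\neq0$. Put $(v,\eta)=\sum c_aZ_a$. Then $v\in\ker H_A$, so $g(v,v)\geq0$ by Lemma~\ref{th:null}(ii). But $g(v,v)+|\eta|^2=-c_0^2$. Hence $c_0=0$, so that $l\geq1$, and
\[
0=\eta=\sum_{a=1}^la\,c_a\,\phi v_{a-1}.
\]
This contradicts the minimality of $l$.
\end{proof}

\section{Rigidity of the focal submanifold}\label{sec:rigidity}

\subsection{The case $r=0$}\hfill

\begin{theorem}\label{th:zero}
If $r=0$, then an open subset of $\Sigma$ is a point, or is congruent to an open part of some $W_{\g w}$.
\end{theorem}

\begin{proof}
By Proposition~\ref{th:nondeg}, $g$ is positive semidefinite on $T$, and $\rho=j$. If $j=0$, then $\Pi_\xi=0$, and $\Ss_\xi=0$ by Lemma~\ref{th:P}(ii). So $\Sigma$ is an open part of a totally geodesic $\F H^l$. This is a point or a $W_{\g w}$ with $\g w$ an $\F$-subspace.

Assume $j\geq1$ and let $0\neq A\in T_0$. For $C\in T_0$, equation \eqref{eq:shift} gives
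\[
0=\Theta_A(C,C)=H_A(C,C)+g\bigl(y(A,C),y(A,C)\bigr).
\]
Both terms are nonnegative. Hence $y(A,C)=0$, and $C\in\F A$ by Lemma~\ref{th:null}(ii). So $T_0\subset\F A$, and the point $[A]$ depends only on $\tau$. Let $(\tau,Z)\in\Ll^*$ correspond to $(x,\xi)$, and use the notation of Lemma~\ref{th:null}. The form $H_Z$ is definite on $T_0$ and has rank $j$ on $T$, so
\begin{equation}\label{eq:split}
T=T_0\oplus(T\cap\hat{\g v}).
\end{equation}

\emph{Step 1: $T\subset\ker H_A$.} Suppose that $v\in T\setminus\ker H_A$. Since $\g q=\F Z\oplus\ker H_A$, there is a nonzero $Z_1\in\F Z$ with $Z_1-v\in\ker H_A$. Then $Z_1\perp T_0$, so $Z_1\in\Lambda$ by \eqref{eq:split}. After scaling $v$, we may replace $Z$ by $Z_1$; this does not change $x$ or $B$. By \eqref{eq:split}, we may also assume $v=\hat X$ with $X\in\g v$.

Since $Z+\hat B\in\F A$, we get $\hat X+\hat B\in\ker H_A\cap\hat{\g v}=\g q_0$. By Lemma~\ref{th:null}(iv), $\pr_{\F B}X=-B$. By Proposition~\ref{th:Q}(i), $X$ is the $\g v$-component of a normal vector of $\Sigma$. This contradicts Lemma~\ref{th:horocycle}.

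Thus $T\cap\hat{\g v}\subset\g q_0$. By Proposition~\ref{th:Q}(i) again, $\nu_x\Sigma\perp\F B$, that is,
\begin{equation}\label{eq:tangent}
\F B\subset T_x\Sigma .
\end{equation}

\emph{Step 2: $[A]$ is constant.} Write $Z+A=\Ad(e^K)Z$ with $K\in\g g_2(B)$. Every $v\in T\cap\hat{\g v}$ lies in $\g q_0$ and so commutes with $K$. Hence $v\in\ker H_{Z+A}$. Proposition~\ref{th:Q}(i), applied at $Z$ and at $Z+A$, gives $\II_A(v,v)=0$. Together with $y(A,C)=0$ and \eqref{eq:split}, this shows that $\II_A=0$ on $T$.

Extend $A$ to a section of $T_0$ with $\nabla_AA=0$, and let $I$ be a Jacobi field as in \eqref{eq:nulljacobi}. By Step 1, $\phi I=0$, so $\phi I'=0$ and $I''=0$. Differentiating $g(I',I)=-\II_A(I,I)=0$ gives $g(I',I')=0$. Hence $I'\in\F A$, and so $\nabla_vA\in\g q_1$ for all $v\in T$.

Regard $A$ as a map from $\Sigma^*$ to $\g g$. Its derivative in the direction $v\in T\subset\g q_1\oplus\g q_0$ is $\nabla_vA+[v,A]$, which lies in $\g n=\g g_1(B)\oplus\g g_2(B)$. On the other hand, the velocity of $[A]$ is represented by some $u\in\g g_{-1}(B)\oplus\g g_{-2}(B)$, and the derivative of $A$ is congruent to $[u,A]$ modulo $\g n$. So $[u,A]=0$. As $A$ belongs to an $\g{sl}_2$-triple with neutral element $2B$, this forces $u=0$.

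\emph{Step 3.} Take the Iwasawa decomposition whose point at infinity is $[A]$. By \eqref{eq:tangent}, an open subset of $\Sigma$ is open in the preimage of a submanifold $\Sigma_0\subset\g g_1$, as in Subsection~\ref{sec:W}. By \eqref{eq:W}, $\tr\Ss_\xi^2=2\tr\Pi_\xi+\tr(\Ss^0)^2$. Lemma~\ref{th:P}(ii) gives $\Ss^0=0$. So $\Sigma_0$ is open in an affine subspace, and this part of $\Sigma$ lies in a translate of some $W_{\g w}$.
\end{proof}

\subsection{The case $r\geq1$}\hfill

We shall follow $\Sigma$ to infinity along a curve in a fiber of $\Ll^*$. First we choose its endpoint.

\begin{lemma}\label{th:endpoint}
If $r\geq1$, there are null vectors $Z_\pm\in\Lambda$ with $g(Z_+,Z_-)=-\frac12$ and $\F Z_+\cap T_0=0$.
\end{lemma}

\begin{proof}
The orthogonal complement of $\pr_{\g v}\nu$ in $\g v$ is $\ker\Pi$, of dimension $d-\rho$. So Proposition~\ref{th:Q}(i) gives $\dim T=p-d+2\rho$. As $g|_T$ has index $r=\rho-j$, the maximal dimension of a spacelike subspace of $\Lambda$ is
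\[
d_+=d-\rho-j=d-r-2j .
\]
We have $j\leq2$. For $q\leq3$ this follows from $r+j=\rho\leq q$. For $q=7$ it follows from $2j\leq d-r\leq p/2=4$, by Lemma~\ref{th:P}(iv).

We claim that $d_+\geq1$. Suppose that $d_+=0$, so that $\dim\ker\Pi=j$.

If $j=0$, then $d=r\leq q$ and $k>q$. Given $0\neq X\in T_x\Sigma$, there is then a unit normal $\eta\perp\F X$. So $\rank\Pi_\eta<r$, contrary to Proposition~\ref{th:Q}(iii).

If $j\geq1$, associate with each nonzero $A\in T_0$ the vectors $B=B(A)$ and $Y=Y(A)$ of the proof of Lemma~\ref{th:horocycle}. The vector $\hat Y$ is the $\hat{\g v}$-component of $A$, so $A\mapsto Y$ is a linear isomorphism $T_0\to\ker\Pi$. Also $B\perp Y$ and $B(-A)=B(A)$. The orthogonal complement of $\pr_{\F B}\nu$ in $\F B$ is $T_x\Sigma\cap\F B\subset\ker\Pi$. So by Lemma~\ref{th:horocycle}, $B$ is never orthogonal to $\ker\Pi$. For $j=1$ this is absurd. For $j=2$, let $Y^\perp$ be $Y$ rotated by a right angle in $\ker\Pi$. The continuous function $\langle B,Y^\perp\rangle$ on $T_0\setminus\{0\}$ is odd, so it has a zero, which is again a contradiction.

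Thus $\Lambda$ contains null vectors $Z_\pm$ with $g(Z_+,Z_-)=-\frac12$. If $T_0$ lies in a single space $\F A$, then one of them is not in $\F A$, and we call that one $Z_+$. Otherwise $j=2$. Suppose then that $Z_+\in\F A$ for some nonzero $A\in T_0$, and take $C\in T_0\setminus\F A$. We replace $Z_+$ by $Z_++C$. If $\F(Z_++C)$ met $T_0$ nontrivially, it and $\F A$ would both contain a plane of the three-dimensional space $\R Z_+\oplus T_0$. They would then coincide, giving $C\in\F A$.
\end{proof}

\begin{lemma}\label{th:one}
If $r\geq1$, then $m\geq1$.
\end{lemma}

\begin{proof}
Take $Z_\pm$ as in Lemma~\ref{th:endpoint}, put $Z=Z_++Z_-$, and let $(x,\xi)$ correspond to $(\tau,Z)$. Let $\ell$ be the line through $x$ and $[Z_+]$. By Lemma~\ref{th:null}, the reflection in $\ell$ acts on $\g q$ with $(-1)$-eigenspace $\F\xi\oplus\widehat{T_x\ell}$, which contains $Z$ and $Z_+$. It therefore contains $Z_-$, so $[Z_-]$ is a point at infinity of $\ell$.

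Let $a_t$ be the transvections along the geodesic from $[Z_-]$ to $[Z_+]$. They fix $\tau$. By Lemma~\ref{th:null}, applied at a point of this geodesic, they act by $e^{\pm t}$ on $\g q_{\pm1}:=\F Z_\pm$ and trivially on the orthogonal complement $\g q_0$ of these two spaces. Moreover $\g q_1\oplus\g q_{-1}=\F\xi\oplus\widehat{T_x\ell}$. Denote the projections by $\pr_1,\pr_0,\pr_{-1}$, and put $\varepsilon=e^{-2t}$. The curve
\[
Z(t)=a_tZ=e^t(Z_++\varepsilon Z_-)
\]
lies in $\Ll^*$ and projects to $a_tx$. Let $L(t)$ be the image under $a_{-t}$ of the tangent space of $\Ll^*$ at $Z(t)$. It is an admissible subspace at $(\tau,Z)$.

\emph{Step 1: there is an $r$-dimensional subspace $N_+\subset T\cap\g q_1\cap\ker\II_{Z_+}$.} Along a sequence $t\to\infty$, the spaces $L(t)$ converge to an admissible $L_\infty$. By Proposition~\ref{th:Q}(iii), the space $T$ of $L_\infty$ contains a negative definite subspace of dimension $r$. The projection $\pr_1$ is injective on it, because $g\geq0$ on $\g q_0\oplus\g q_{-1}$. Let $N_+$ be its image.

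An element $v$ of this negative definite subspace comes from a convergent sequence in the spaces $L(t)$. So $v=\lim a_{-t}w_t$ with $w_t\in T$, and $\II_{Z(t)}(w_t,w)=-g(u_t,a_{-t}w)$ for $w\in T$, with $u_t$ bounded. Then $e^{-t}w_t\to\pr_1v$, so $\pr_1v\in T$. Also
\[
e^{2t}\,\II_{Z_++\varepsilon Z_-}(e^{-t}w_t,w)=\II_{Z(t)}(w_t,w)=O(e^t),
\]
so $\II_{Z_+}(\pr_1v,w)=0$.

\emph{Step 2: constant rank.} Define $\pi_\varepsilon\colon T\to\F Z$ by
\[
\pi_\varepsilon=e^{-t}\pr_{\F Z}\circ\,a_{-t}=\pr_{\F Z}\circ\,(\pr_{-1}+\varepsilon\pr_1).
\]
For $\varepsilon>0$ its kernel is $T\cap\ker H_{Z(t)}$, so it has rank $\rho$. The rank of $\pi_0$ is $\dim\pr_{-1}T$. Since $\g q_1\cap T_0=0$, the map $\pr_{-1}$ is injective on $T_0$, and $g$ embeds $N_+$ into the dual of $\pr_{-1}T/\pr_{-1}T_0$. Hence $\rank\pi_0\geq r+j=\rho$. So $\pi_\varepsilon$ has constant rank for $\varepsilon\geq0$.

\emph{Step 3: a normal vector of $\Sigma$ that becomes tangent to $\ell$.} By Step 2, a nonzero $v(0)\in N_+$ extends to a smooth curve $v(\varepsilon)\in\ker\pi_\varepsilon$, $\varepsilon\geq0$. The functional $\II_{Z_++\varepsilon Z_-}(v(\varepsilon),\cdot)$ is zero for $\varepsilon=0$. For $\varepsilon>0$ it vanishes on $\ker\pi_\varepsilon$, by Proposition~\ref{th:Q}(i). So it equals $H_Z(U(\varepsilon),\pi_\varepsilon\,\cdot)$ for a smooth curve $U(\varepsilon)\in\pi_\varepsilon T\subset\g z$ with $U(0)=0$.

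Define $X(t)\in\g v$ by $\hat X(t)=a_{-t}v(\varepsilon)$. Proposition~\ref{th:Q}(i), applied to $L(t)$, shows that $a_t(X(t)+U(\varepsilon))$ is normal to $\Sigma$ at $a_tx$. Both $e^tU(\varepsilon)$ and
\[
e^t\hat X(t)=\pr_1v(\varepsilon)+e^t\pr_0v(\varepsilon)+e^{2t}\pr_{-1}v(\varepsilon)
\]
are smooth functions of $e^{-t}$ up to $e^{-t}=0$. The first tends to $0$. The second tends to the nonzero vector $v(0)+\pr_{-1}v'(0)$ of $\g q_1\oplus\g q_{-1}$. After normalization we get unit vectors $\eta(t)\in T_x\bar M$ such that $a_t\eta(t)$ is normal to $\Sigma$, $\eta(t)\to\eta_\infty\in T_x\ell$, and $\eta'(t)\to0$.

\emph{Step 4.} Let $K$ be the Killing field that generates $a_t$. The vector $K_x\in T_x\ell$ is tangent to $a_{-t}\Sigma$ for all $t$, so $\eta_\infty\perp K_x$. On the real hyperbolic space $\ell$, the field $K$ is orthogonal to a foliation by totally geodesic hypersurfaces. Hence $\bar\nabla_{\eta_\infty}K=cK_x$ for some $c\in\R$. For the submanifolds $a_{-t}\Sigma$ at $x$ we obtain
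\[
\Ss_{\eta(t)}K_x=\bigl(\eta'(t)+\bar\nabla_{\eta(t)}K\bigr)^\top\to cK_x,\qquad \Pi_{\eta(t)}K_x\to K_x .
\]
So $P_{\eta(t)}(z)K_x\to(z^2+cz+1)K_x$. The operators $P_{\eta(t)}(z)$ are bounded in $t$, by Lemma~\ref{th:P}(ii). Therefore both roots of $z^2+cz+1$ are roots of \eqref{eq:det}. Their product is $1$ and all $\mu_a\leq1$, so some $\mu_a$ equals $1$.
\end{proof}

\begin{theorem}\label{th:positive}
If $r\geq1$, then an open subset of $\Sigma$ is an open part of a totally geodesic $\R H^n\subset\C H^n$, $\C H^n\subset\HH H^n$ or $\HH H^2\subset\OO H^2$.
\end{theorem}

\begin{proof}
By Lemma~\ref{th:one}, $m\geq1$. Fix $x$, and consider the pairs $(\xi,X)$ with $(x,\xi)\in\Ll$ and $X$ a unit vector of the space $\mathcal E$ of Lemma~\ref{th:P}(iii). They form a manifold of dimension $k+m-2$. Map it to the unit sphere of $T_x\Sigma$ by $(\xi,X)\mapsto X$. Since $\F X=\F\xi$, each fiber lies in the unit sphere of $\nu\cap\F\xi$, which has dimension $q-\rho$. Hence
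\[
k-d\leq q+1-\rho-m .
\]
By Lemma~\ref{th:P}(iv), $k-d\geq q+1-2m$. So $\rho\leq m$, while $m\leq r\leq\rho$. Thus $\rho=m$ and $k-d=q+1-2m$. It follows that $T_x\Sigma=\mathcal E\oplus\ker\Pi_\xi$, and so $\Ss_\xi=0$ by Lemma~\ref{th:P}(i). As $\Ll$ is open in $\nu^1\Sigma$, an open subset of $\Sigma$ is totally geodesic.

By Wolf's classification \cite{Wo}, a connected totally geodesic submanifold of $\F H^n$ lies in a line, or is an open part of an $\F'H^l$, where $\F'\subset\F$ is a real division subalgebra and $l\leq n$. Since $\Pi_\eta\neq0$ for every unit normal $\eta$, our submanifold lies in no hyperplane. So it is open in $\F'H^n$ with $\F'\neq\F$. Put $f=\dim\F'$. Taking a unit normal $\xi\in\F X$, with $X$ tangent, gives $m=\dim(T_x\Sigma\cap\F\xi)=f$. Then
\[
n(q+1-2f)=k-d=q+1-2f .
\]
Since $n\geq2$, we conclude that $2f=q+1$.
\end{proof}

\section{Proofs of the Main Theorem and Theorem~\ref{th:moduli}}\label{sec:proof}

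\begin{proof}[Proof of the Main Theorem]
The examples (i)--(iii) are homogeneous \cite{BB}, hence isoparametric. For (iv) and (v), see Subsection~\ref{sec:W}.

Conversely, let $M$ be connected and isoparametric, and not contained in a horosphere. We apply Proposition~\ref{th:core}, and choose $\Ll$ inside the set of normal geodesics of $M$. By Theorems~\ref{th:zero} and~\ref{th:positive}, a nonempty open subset of $M$ lies, up to congruence, in one of the hypersurfaces (i), (ii), (iv), (v). That hypersurface is closed and real analytic. The hypersurface $M$ has constant mean curvature, so it is real analytic too. Being connected, it is an open part of that hypersurface.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:moduli}]
All horosphere families are congruent, and they have no minimal leaf. In each of the other families, the submanifold $\Sigma$ is the focal leaf or, if there is none, the only minimal leaf. So it suffices to classify the submanifolds $\Sigma$ up to congruence. A point and the submanifolds in (ii) each form one class. They differ from every $W_{\g w}$, because $W_{\g w}$ contains a line.

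Any two Iwasawa decompositions are conjugate, so we fix one. If an element of $K_0$ maps $\g w$ to $\g w'$, then it maps $W_{\g w}$ to $W_{\g w'}$. Conversely, let an isometry map $W_{\g w}$ to $W_{\g w'}$. By homogeneity we may assume that it fixes $o$.

If $W_{\g w}$ is totally geodesic, then $\g w$ and $\g w'$ are $\F$-subspaces of the same dimension, by \eqref{eq:W}. Such subspaces are conjugate under $K_0$.

Otherwise $\g w\neq0$. By \eqref{eq:W}, at each point of $W_{\g w}$ the operator $\Ss_\xi^2-\Pi_\xi=\Nn\Nn^t$ has image in $\g g_2$, and it is nonzero for some $\xi$. So the extrinsic geometry of $W_{\g w}$ determines the lines that are fibers of $W_{\g w}\to\g w$. It therefore determines their only common point at infinity. The isometry fixes this point, so it belongs to $K_0$, and it maps $\g w$ to $\g w'$.
\end{proof}

\end{document}
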